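\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[centering,text={15cm,22cm}]{geometry}

\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{thm}[prop]{Theorem}
\newtheorem{conjecture}[prop]{Conjecture}
\theoremstyle{definition}
\newtheorem{defn}[prop]{Definition}

\renewcommand{\O}{\mathcal{O}}
\renewcommand{\P}{\mathcal{P}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\cc}{\mathbb{C}}
\newcommand{\zz}{\mathbb{Z}}
\newcommand{\qq}{\mathbb{Q}}
\newcommand{\pp}{\mathbb{P}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\Mov}{\overline{\operatorname{Mov}}}
\newcommand{\tor}{\operatorname{tor}}

\begin{document}
\title[Towers of BPS invariants]{Towers of BPS invariants and the movable cone of a Calabi-Yau threefold}
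\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the set of curve classes with a nonzero Gopakumar-Vafa (BPS) invariant on a projective Calabi-Yau threefold of arbitrary Picard number. For every polarization we prove a Castelnuovo bound for these invariants which is sharp up to an additive constant, and we construct rays containing infinitely many such classes. We then compare the cone spanned by these rays with the dual of the movable cone. For a threefold general in moduli, we show that a big divisor lies in the closed movable cone if and only if it is nonnegative on all of these rays. For general Mori dream threefolds, under a condition on their genus one fibrations, the two cones are equal. For such threefolds this proves the all genus form of the infinity cone conjecture and the convex hull form of the tower weak gravity conjecture.
\end{abstract}

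\maketitle
\tableofcontents

\section{Introduction}
\subsection{Overview}
Let $X$ be a smooth complex projective threefold with $K_X\cong\O_X$ and $H^1(\O_X)=0$. We write $N^1$ and $N_1$ for the real vector spaces of divisors and of curves modulo numerical equivalence, and $N^1_\zz$ for the lattice in $N^1$. The Gromov-Witten invariants $N_{g,\beta}$ of $X$ determine its BPS invariants $n_{g,\beta}$ by
$$\sum_{g,\,\beta\ne0}N_{g,\beta}\lambda^{2g-2}\mathbf t^\beta=\sum_{g,\,\beta\neq0}n_{g,\beta}\sum_{k\ge1}\frac1k\Big(2\sin\frac{k\lambda}2\Big)^{2g-2}\mathbf t^{k\beta}.$$
These are integers, and for fixed $\beta$ they vanish when $g$ is large \cite{IP,DIW}.

Gholampour and Jiang \cite{GJ} computed the BPS invariants of the noncompact threefold $S\times\cc$, where $S$ is an ADE resolution. They are nonzero exactly in genus zero and in the classes of the positive roots. We borrow this language for $X$.

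\begin{defn}
A class $\beta$ is a \emph{root} if $n_{g,\beta}\ne0$ for some $g$. The largest such $g$ is denoted by $g(\beta)$. A ray in $N_1$ is a \emph{tower} if it contains roots with $g(\beta)$ arbitrarily large. We denote by $\C$ the closed convex cone spanned by the towers.
\end{defn}

The cone $\C$ plays the role of the imaginary cone of an infinite root system, which is dual to the Tits cone. String theory predicts a similar duality, with the closed cone $\Mov(X)$ of movable divisors in place of the Tits cone.

\begin{conjecture}\label{con}
Let $X$ be very general in its deformation family.
\begin{enumerate}
\item[A)] \emph{(Tower weak gravity conjecture \cite{AHR}.)} Each rational ray in the interior of the dual of the effective cone of divisors contains infinitely many roots.
\item[B)] \emph{(Infinity cone conjecture \cite{GHMMR}.)} $\C=\Mov(X)^\vee$.
\end{enumerate}
\end{conjecture}

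These are the all genus forms of the predictions. The cited papers test them on genus zero invariants obtained from mirror symmetry, and the cone in \cite{GHMMR} is defined with genus zero invariants. Since BPS invariants are signed counts, the existence of curves in a class does not show that it is a root.

We find roots by looking at curves of very high genus, which are controlled by sheaves on surfaces of small degree. The idea goes back to Katz, Klemm and Vafa \cite{KKV} and to Denef and Moore \cite{DM}. Toda \cite{Toda-P2} used it for the local projective plane. In Picard number one, wall-crossing formulas between curve counts and rank zero invariants are given in \cite{AFKPS,AKP}, building on Feyzbakhsh and Thomas \cite{FT}, and Castelnuovo bounds are proven in \cite{LR,LLPZ}. Our wall-crossing formula is of the same kind. We derive it for every Picard number inside the category of coherent sheaves, by a Hall algebra argument modeled on \cite{Bridgeland}. The relation between genus zero invariants and the walls of the K\"ahler cone was studied by Wilson \cite{Wilson2}.

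\subsection{The main results}
Let $H$ be an ample divisor. A nonzero effective class $D\in N^1_\zz$ is called \emph{active} if some Donaldson-Thomas invariant counting $H$-slope semistable two dimensional sheaves with $\ch_1=D$ is nonzero. Active classes exist (see Section \ref{sec:rank0}). Put
$$T(H)=\min\{H^2D\mid D\text{ is active}\}.$$
The finitely many classes attaining this minimum are called \emph{lightest}. Our first result needs no hypothesis on $X$ or $H$.

\begin{thm}\label{thm:tower}
\begin{enumerate}
\item[i)] There is a constant $C$ such that every root satisfies
$$g(\beta)\le\max_{D\text{ lightest}}\frac{\big(H\beta+\frac12HD^2\big)^2}{2\,T(H)}+C.$$
\item[ii)] Let $D$ be a lightest class. There are an open cone $U\subset N^1$ containing $H$, a rational class $\ell_0\in N^1$ and a number $\kappa\in\qq$ with the following property. For all but finitely many $\ell\in U\cap(\ell_0+N^1_\zz)$, the class $D\ell$ is a root and
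$$g(D\ell)=\tfrac12D\ell(\ell+D)+\kappa.$$
\end{enumerate}
\end{thm}

Taking $\ell=\ell_0+kH$ shows that i) is sharp up to the value of $C$. If $N\ell_0$ is integral, then the coset $\ell_0+N^1_\zz$ is stable under multiplication by $1+jN$ for all $j$. So ii) gives:

\begin{cor}\label{cor:HD}
Let $D$ be a lightest class for $H$. After shrinking $U$, the towers are dense among the rays of $D\cdot U$. In particular $HD\in\C$.
\end{cor}

By a \emph{model} we mean a projective minimal model birational to $X$. A prime divisor on a model is \emph{exceptional} if it is contracted by an extremal divisorial contraction of that model. We call $X$ \emph{general} if $\chi(\O_E)>0$ for every exceptional divisor $E$ on every model. This excludes only divisors contracted to curves of positive genus, which disappear in a very general deformation \cite{Wilson1,Wilson2}.

\begin{thm}\label{thm:cone}
We have $\Mov(X)\subset\C^\vee$. If $X$ is general, a big class lies in $\Mov(X)$ if and only if it lies in $\C^\vee$. If moreover the classes $L$ of the following four types are dense in the boundary of $\Mov(X)$, then $\C=\Mov(X)^\vee$.
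\begin{enumerate}
\item[a)] On some model $L$ is nef and $L^2=0$.
\item[b)] On some model $L$ is nef and $L^2E=0$ for an exceptional divisor $E$.
\item[c)] $L$ is the pullback of a nef class under a flat morphism with integral fibers from a model to a smooth rational surface.
\item[d)] $L$ is an eigenvector of a birational automorphism, with positive eigenvalue different from $1$.
\end{enumerate}
Every big class in the boundary is of type b).
\end{thm}

A prime divisor is \emph{degenerate} for a fibration over a surface if it maps to a point, or if it is one of several prime divisors mapping onto the same curve.

\begin{cor}\label{cor:mds}
Let $X$ be general and a Mori dream space. Suppose that each genus one fibration on each model either has a degenerate divisor, or is flat with integral fibers over a smooth rational surface. Then Conjecture \ref{con} B) holds for $X$. In particular, every class in the interior of the dual of the effective cone is a positive combination of finitely many towers.
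\end{cor}

Finally, we can say which contractions behave like the ADE resolutions.

\begin{cor}\label{cor:finite}
Let $X$ be general and let $f:X\to\overline X$ be a birational morphism to a normal projective variety. If $f$ contracts a divisor to a point, then the kernel of $f_*$ contains a tower. Otherwise $g(\beta)=0$ for every root in this kernel.
\end{cor}

These results fall short of the full Conjecture \ref{con}. When the Picard number is at least two we obtain part A) only for the rays in Corollary \ref{cor:HD}. Part B) remains open when the density hypothesis of Theorem \ref{thm:cone} fails. We prove no nonvanishing in genus zero.

\subsection{Outline}
Section \ref{sec:inv} introduces the counting invariants and establishes the properties of lightest classes. Section \ref{sec:wall} proves the wall-crossing formula. Section \ref{sec:app} deduces Theorem \ref{thm:tower} from it, and Section \ref{sec:cone} proves Theorem \ref{thm:cone} and its corollaries. Section \ref{sec:ex} works out the elliptic threefold over $\pp^2$.

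\section{Counting invariants}\label{sec:inv}
Theorem \ref{thm:tower} is unchanged when $H$ is rescaled. Until Section \ref{sec:cone} we therefore take $H$ very ample, and we write $h=H^3$ and $T=T(H)$. The letter $C$ denotes positive constants depending only on $(X,H)$, which may change from line to line.

\subsection{Curves}\label{sec:curves}
Let $I_{n,\beta}$ be the Donaldson-Thomas invariant of ideal sheaves with Chern character $(1,0,-\beta,-n)$. Put $Z_\beta=\sum_nI_{n,\beta}q^n$ and $Z=\sum_\beta Z_\beta\mathbf t^\beta$, so that $Z_0\in1+q\zz[[q]]$. Define
$$P_\beta(q)=\sum_gn_{g,\beta}\,(q+2+q^{-1})^{g-1}\in\zz((q)).$$
If $\beta$ is a root, the lowest term of $P_\beta$ is $n_{g(\beta),\beta}\,q^{1-g(\beta)}$. The GW/PT correspondence of Pardon \cite{Pardon} and the DT/PT correspondence \cite{Bridgeland} give
\begin{equation}\label{equ:GV}
\log(Z/Z_0)=\sum_{\beta\neq0}\sum_{k\ge1}\frac1kP_\beta\big(-(-q)^k\big)\mathbf t^{k\beta}.
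\end{equation}
In particular, roots are effective.

\subsection{Two dimensional sheaves}\label{sec:rank0}
For a sheaf $F$ of class $\gamma=(0,D,-\delta,m)$ with $D\ne0$ we put
$$\tau(F)=H^2D,\qquad\mu(F)=-H\delta/H^2D.$$
Only finitely many effective classes $D$ have bounded $\tau$. Let $J(\gamma)\in\qq$ be the Joyce-Song invariant \cite{JS} of the pure $\mu$-semistable sheaves of class $\gamma$. It is zero if there is no such sheaf. By definition, $D$ is active if $J(0,D,-\delta,m)\ne0$ for some $\delta$ and $m$. Tensoring with $\O(-B)$ acts by
\begin{equation}\label{equ:twist}
\delta\mapsto\delta+BD,\qquad m\mapsto m+B\delta+\tfrac12B^2D.
\end{equation}

We use two facts from \cite[Section 3.3]{HL}. Pure sheaves with a fixed Hilbert polynomial and with $\mu_{\max}$ bounded above form a bounded family. A pure two dimensional sheaf satisfies the Le Potier-Simpson estimate
\begin{equation}\label{equ:LPS}
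h^0(F)\le\tfrac12\tau(F)\max\{0,\mu_{\max}(F)+c\}^2,
\end{equation}
where $c$ depends only on $\tau(F)$.

\begin{lem}\label{lem:bound}
For semistable sheaves with $\tau$ bounded, the number $m-(H\delta)^2/2\tau$ is bounded above.
\end{lem}
\begin{proof}
This number is unchanged by tensoring with $\O(H)$, so we may assume $0\le\mu(F)<1$. The sheaf $F^D=\mathcal Ext^1(F,\O_X)$ is semistable of slope $-\mu(F)$, and $h^2(F)=h^0(F^D)$. Hence $\chi(F)=m+c_2(X)D/12$ is bounded above by \eqref{equ:LPS}.
\end{proof}

The existence of active classes comes from the following result.

\begin{thm}[\cite{FT,LLPZ,Rekuski}]\label{thm:FT}
The Donaldson-Thomas invariant of Gieseker semistable sheaves in any class of positive rank is a polynomial, without constant term, in the invariants of Gieseker semistable two dimensional sheaves.
\end{thm}

Feyzbakhsh and Thomas construct this polynomial by iterating the Joyce-Song formula, a procedure which produces no constant term. They assume a Bogomolov-Gieseker type inequality. That assumption is removed in \cite[Theorem 6.1]{LLPZ} and in \cite{Rekuski}.

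By \cite[Theorem 5.18]{JS}, the two dimensional Gieseker invariants are in turn polynomials without constant term in the $J(\gamma)$. The invariant of the class of $\O_X$ is the number of torsion line bundles, which is nonzero. So some $J(\gamma)$ is nonzero. This is our only use of Theorem \ref{thm:FT}, and it is not needed when Lemma \ref{lem:active} applies.

\subsection{Lightest classes}
For $D\in N^1_\zz$ let $V_D=D\cdot N^1\subset N_1$. The formula $Q_D(DB)=DB^2$ defines a nondegenerate quadratic form on $V_D$.

\begin{lem}\label{lem:light}
Let $D$ be a lightest class.
\begin{enumerate}
\item[i)] $J(0,D,-\delta,m)$ is invariant under \eqref{equ:twist} for all $B\in N^1_\zz$.
\item[ii)] If $J(0,D,-\delta,m)\ne0$, then $\delta\in V_D$ and $m\le\frac12Q_D(\delta)+C$.
\item[iii)] For $\delta\in V_D$ we have $Q_D(\delta)\le(H\delta)^2/T$, with equality only for multiples of $HD$.
\end{enumerate}
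\end{lem}
\begin{proof}
i) Let $\gamma=(0,D,-\delta,m)$. The number $J(\gamma e^{-B})$ counts sheaves of class $\gamma$ which are semistable for the slope
$$\mu_t(F)=\mu(F)-t\,BH\ch_1(F)/\tau(F)$$
at $t=1$. For $0\le t\le1$ the difference $\mu_t-\mu$ is bounded on the subsheaves that occur. So the semistable sheaves of class $\gamma$ for all these $t$ form a bounded family, and there are finitely many walls. The wall-crossing formula \cite[Theorem 5.18]{JS} writes $J(\gamma e^{-B})-J(\gamma)$ as a linear combination of products $J(\gamma_1)\cdots J(\gamma_r)$ with $r\ge2$. Here the classes $\ch_1(\gamma_i)$ are nonzero and effective, with sum $D$. Each has $\tau<T$, so every product vanishes.

ii) Let $B$ be integral with $BD=0$. Twisting by $kB$ fixes $\delta$ and adds $kB\delta$ to $m$, for all $k\in\zz$. By i) and Lemma \ref{lem:bound} we get $B\delta=0$. Thus $\delta\in V_D$. The possible values of $\delta$ lie in a lattice of $V_D$, so they fall into finitely many cosets of $D\cdot N^1_\zz$. Since $m-\frac12Q_D(\delta)$ is invariant under \eqref{equ:twist}, the bound follows from Lemma \ref{lem:bound}.

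iii) Twist a class with $J\ne0$ by $kB$ and let $k\to\infty$ in Lemma \ref{lem:bound}. This gives $DB^2\le(HDB)^2/T$. So $Q_D$ is negative semidefinite on the orthogonal complement of $HD$. It is nondegenerate there, hence negative definite.
\end{proof}

\subsection{Two sources of active classes}
\begin{lem}\label{lem:active}
The following classes are active for every ample $H$.
\begin{enumerate}
\item[i)] An exceptional divisor $E\subset X$ with $\chi(\O_E)>0$.
\item[ii)] The divisor $S=\pi^{-1}(R)$, where $\pi:X\to Y$ is flat with integral fibers, $Y$ is a smooth rational surface, and $R$ is a $(-1)$-curve, a ruling of a Hirzebruch surface or a line in $\pp^2$.
\end{enumerate}
\end{lem}
\begin{proof}
i) The divisor $E$ is covered by curves on which it is negative, so it is the only effective divisor in its numerical class. Hence the pure sheaves $F$ with $\ch(F)=\ch(\O_E)$ are torsion free of rank one on $E$, and they are all stable. There is an ample class $A$ with $AE^2<0$. Indeed, any $A$ works if $E$ is contracted to a point, and otherwise we take $A$ near the pullback of an ample class. Then
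$$A\ch_2(\omega_E)=\tfrac12AE^2<-\tfrac12AE^2=A\ch_2(F),$$
so $H^2(F)^*=\operatorname{Hom}(F,\omega_E)=0$. As $\chi(F)>0$, there is an injection $\O_E\to F$. It is an isomorphism because the Chern characters agree. The moduli scheme thus has a single point, and $J(\ch\O_E)$ is its length.

ii) An effective divisor numerically equivalent to $S$ is vertical. Since the fibers are integral, it is the preimage of a member of $|R|$, and it is integral. We have $R^1\pi_*\O_X=\omega_Y$, so $H^1(\O_S)=0$ and $\chi(\O_S)=-K_YR>0$.

Let $F$ be pure of class $\ch(\O_S)$, and choose $R$ so that $F$ is supported on $S$. If $H^0(F)\ne0$, then $F\cong\O_S$ as before. Otherwise $H^2(F)\neq0$, so $F=I_\Gamma\otimes\omega_S$ for a subscheme $\Gamma\subset S$. Its class is $R^2$ times that of a fiber, and $\chi(\O_\Gamma)=0$. Hence either $R^2=0$ and $\Gamma$ is empty, or $R^2=1$ and $\Gamma$ is a fiber. In both cases $F\cong\O_S$ again.

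Since $H^1(\O_S)=0$, the tangent space to the moduli scheme is $H^0(\O_S(S))$, of dimension $\dim|R|$. So the moduli scheme is the projective space $|R|$, and $J(\ch\O_S)$ is $1$, $-2$ or $3$.
\end{proof}

\section{Wall-crossing}\label{sec:wall}
Put $\eta=1/(20T)$ and $\Theta=2/\eta$. In this section $d$ is an integer, sufficiently large in terms of $(X,H)$, and $s=\lceil\eta d\rceil$.

\subsection{Rank one sheaves with torsion}
Let $\F$ be the category consisting of $0$ and the pure two dimensional sheaves with $\mu_{\max}<-s$. It is closed under subsheaves and extensions. For a class $v$ of rank one put $\theta(v)=-H^2\ch_1(v)$. We call $v$ \emph{admissible} if
$$\theta(v)\ge0\qquad\text{and}\qquad H\ch_2(v)\ge s\,\theta(v)-d.$$
Subtracting the class of an object of $\F$ preserves admissibility.

By the Hodge index theorem, a torsion free sheaf $I$ of rank one satisfies
\begin{equation}\label{equ:hodge}
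H\ch_2(I)\le\theta(I)^2/2h.
\end{equation}
If its class is admissible, this leaves a gap in the possible values of $\theta(I)$:
\begin{equation}\label{equ:gap}
\theta(I)\le sh\quad\Longrightarrow\quad\theta(I)\le2d/s\le\Theta.
\end{equation}

\begin{defn}
Let $\E$ be the collection of rank one sheaves $E$ of admissible class such that $\tor E\in\F$ and $\theta(E/\tor E)\le\Theta$. A quotient $Q$ of $E$ is \emph{small} if $Q\in\F$ and $\tau(Q)\le\sqrt d$. Let $\I\subset\E$ consist of the torsion free sheaves, and let $\P\subset\E$ consist of the sheaves with no nonzero small quotient.
\end{defn}

\begin{lem}\label{lem:filt}
A sheaf $E$ of admissible class lies in $\E$ if and only if there is an exact sequence $0\to K\to E\to Q\to0$ with $K\in\P$ and $Q\in\F$. The subsheaf $K$ is then unique.
\end{lem}
\begin{proof}
Let $E\in\E$, and let $Q\in\F$ be a quotient with $\tau(Q)\le2\sqrt d$ and kernel $K$. Then $\tor K\in\F$, the class of $K/\tor K$ is admissible, and
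$$\theta(K/\tor K)\le\theta(E/\tor E)+\tau(Q)\le sh.$$
By \eqref{equ:gap} we get $K\in\E$, and so $\tau(Q)\le\theta(K)\le\Theta$.

It follows that the image of $E$ in the direct sum of two small quotients is small. A surjection between pure sheaves with the same $\tau$ is an isomorphism. Hence there is a small quotient $Q_{\max}$ through which all the others factor. If its kernel had a nonzero small quotient, the resulting extension of $Q_{\max}$ would be a larger small quotient of $E$. So the kernel lies in $\P$.

Conversely, take a sequence as in the statement. Then $\tor E$ is an extension of a subsheaf of $Q$ by $\tor K$, and $\theta(E/\tor E)\le\theta(K/\tor K)$. So $E\in\E$. Moreover $\tau(Q)\le\theta(K)\le\Theta$, so $Q$ is small. The kernel of $Q_{\max}\to Q$ is a small quotient of $K$, and is therefore zero.
\end{proof}

\subsection{An empty chamber}
The proof of the next lemma follows Reider's method \cite{Reider}.

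\begin{lem}\label{lem:empty}
If $E\in\P$ has class $(1,0,-\beta,-n)$ with $H\beta=d$, then $-n<d^2/4T$.
\end{lem}
\begin{proof}
We first show that $H^2(E(2sH))=0$. If not, Serre duality gives a nonsplit extension
$$0\to\O(-2sH)\to G\to E\to0.$$
The sheaf $\tor G$ injects into $\tor E$. So it lies in $\F$, and $\theta_1=\tau(\tor G)$ is at most $\Theta$. The rank two sheaf $G_1=G/\tor G$ has
$$H^2\ch_1(G_1)=-2sh-\theta_1,\qquad H\ch_2(G_1)\ge2s^2h-d.$$
For large $d$ this violates the inequality $4h\,H\ch_2\le(H^2\ch_1)^2$, which holds for slope semistable sheaves of rank two by the theorems of Bogomolov and Hodge. So there is an exact sequence $0\to K\to G_1\to R\to0$, with $K$ and $R$ torsion free of rank one, such that
$$\theta(K)<\theta(R),\qquad\theta(K)+\theta(R)=2sh+\theta_1.$$

The saturation of $\O(-2sH)$ in $G_1$ has $\theta\ge2sh-\Theta$, so it is not $K$. Hence $\O(-2sH)\to R$ is injective. Its cokernel $Q$ is a quotient of $E$, and it is nonzero because the extension does not split. Therefore
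$$R^{\vee\vee}=\O(S-2sH),\qquad Q\subset\O_S(S-2sH)$$
for a nonzero effective divisor $S$ with $H^2S=\theta(K)-\theta_1$. Applying \eqref{equ:hodge} to $K$ and $R$ gives
$$2\theta(K)\theta(R)\le(2sh+\Theta)^2-4s^2h^2+2hd.$$
As $\theta(R)\ge sh$, we obtain $H^2S\le\theta(K)\le C$. So $S$ lies in a bounded family independent of $d$, and $\mu_{\max}(Q)\le-2s+C<-s$. Thus $Q$ is small, which contradicts $E\in\P$.

Next, $E/\tor E$ embeds in the numerically trivial line bundle $\det E$. By Kodaira vanishing and \eqref{equ:LPS},
$$\chi(\O(2sH))-2sd-n=\chi(E(2sH))\le h^0(E(2sH))\le\chi(\O(2sH))+\tfrac12\Theta(s+C)^2.$$
Hence $-n\le3\eta d^2+Cd<d^2/4T$.
\end{proof}

\subsection{Wall-crossing formula}
\begin{thm}\label{thm:wall}
Let $d=H\beta$ be sufficiently large and let $-n\ge d^2/4T$. Then there is a finite expansion
\begin{equation}\label{equ:wall}
I_{n,\beta}=\sum_{r\ge1}\ \sum_{\gamma_1,\dots,\gamma_r,\,n',\,\beta'}c\cdot J(\gamma_1)\cdots J(\gamma_r)\,I_{n',\beta'}
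\end{equation}
with rational coefficients $c$ depending on the term. Write $\gamma_i=(0,D_i,-\delta_i,m_i)$ and $D=\sum D_i$. Every term satisfies $H^2D\le\Theta$, $H\delta_i\ge\eta d$, and
\begin{equation}\label{equ:classes}
\beta+\tfrac12D^2=\sum\delta_i+\beta',\qquad-n=\sum m_i-n'+D\beta'-\tfrac16D^3.
\end{equation}
Every term with $r=1$ and $\mu(\gamma_1)<-s$ satisfying these conditions occurs, with $c=\pm\chi(v',\gamma_1)$, where $v'=e^{-D}(1,0,-\beta',-n')$.
\end{thm}
\begin{proof}
We first check finiteness. Suppose that a fixed admissible class is written as the sum of the class of some $I\in\I$ and of the classes $\gamma_i$ of semistable sheaves in $\F$. Then $\sum\tau(\gamma_i)\le\Theta$, so the first Chern classes range over a finite set. Each summand has $H\ch_2$ bounded above, and hence also below. Each summand then has $\ch_3$ bounded above, by Lemma \ref{lem:bound} and by the lower bound for the Euler characteristic of curves of bounded degree. So $\ch_3$ is also bounded below, and all these sheaves lie in a bounded family. In particular, $\E$ and $\P$ are constructible in each class.

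We work in the Hall algebra of stack functions on coherent sheaves \cite[Sections 3 and 5]{JS}, in which the left factor of a product is the subobject. Write $1_\F$, $1_\I$, $1_\E$ and $1_\P$ for the characteristic functions. The torsion filtration and Lemma \ref{lem:filt} give
$$1_\F*1_\I=1_\E=1_\P*1_\F$$
in every admissible class. Admissibility is preserved by subtracting classes from $\F$. Therefore $1_\P=1_\F*1_\I*1_\F^{-1}$ in every admissible class.

By the Harder-Narasimhan filtration, $1_\F$ is the ordered product over $\mu<-s$ of the elements $\exp(\epsilon_\mu)$. Here $\epsilon_\mu=\sum_{\mu(\gamma)=\mu}\epsilon^\gamma$, and $\epsilon^\gamma$ is the virtually indecomposable element which defines $J(\gamma)$. So
$$1_\P=\Big(\prod_{\mu<-s}\exp(\operatorname{ad}\epsilon_\mu)\Big)(1_\I).$$
In the class $(1,0,-\beta,-n)$ the left side is zero by Lemma \ref{lem:empty}.

Now apply the Lie algebra homomorphism of \cite[Theorem 5.14]{JS}. Its target has a basis $x^v$ with $[x^v,x^w]=(-1)^{\chi(v,w)}\chi(v,w)x^{v+w}$. It sends $\epsilon^\gamma$ to $-J(\gamma)x^\gamma$. It sends the part of $1_\I$ of class $v'$ to $-\nu I_{n',\beta'}x^{v'}$, where $\nu$ is the number of torsion line bundles. Dividing by $\nu$ gives \eqref{equ:wall}. The relations \eqref{equ:classes} are the components of $(1,0,-\beta,-n)=v'+\sum\gamma_i$.
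\end{proof}

\section{Applications of the wall-crossing formula}\label{sec:app}
\subsection{A first bound}
\begin{lem}\label{lem:crude}
There is a constant $C_1$ such that $I_{n,\beta}\ne0$ implies $-n\le d^2/2T+C_1d$, where $d=H\beta$.
\end{lem}
\begin{proof}
This holds for $\beta=0$. It holds for $d$ below any fixed bound once $C_1$ is large. We argue by induction for larger $d$, and we may assume $-n\ge d^2/4T$.

Some term of \eqref{equ:wall} is nonzero. In it $H^2D_i\ge T$, and $d'=H\beta'$ satisfies
$$\sum H\delta_i+d'\le d+C,\qquad d'\le(1-\eta/2)d.$$
Since $\beta'$ is effective or zero, $|D\beta'|\le Cd'$. By \eqref{equ:classes}, Lemma \ref{lem:bound} and the induction hypothesis,
$$-n\le\frac{\sum(H\delta_i)^2+d'^2}{2T}+C_1d'+Cd\le\frac{d^2}{2T}+C_1(1-\eta/2)d+Cd.$$
The constant $C$ does not depend on $C_1$, so it suffices to take $C_1\ge2C/\eta$.
\end{proof}

\subsection{The dominant terms}\label{sec:dom}
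Fix a small $\varepsilon>0$, and let $d=H\beta$ be large in terms of $\varepsilon$. The constants $C$ will not depend on $\varepsilon$. We study the coefficient of $q^n$ in $P_\beta$ for
\begin{equation}\label{equ:range}
-n\ge(1-\varepsilon)\,d^2/2T.
\end{equation}

The bound of Lemma \ref{lem:crude} is superadditive in $d$, so it also holds for $\log(Z/Z_0)$. In the M\"obius inversion of \eqref{equ:GV}, the terms with $k\ge2$ therefore satisfy $-n\le d^2/4T+C_1d$. They do not reach the range \eqref{equ:range}. In that range $P_\beta$ agrees with
$$\sum_{p\ge1}\frac{(-1)^{p-1}}{p\,Z_0^{\,p}}\sum_{\substack{\beta_1+\dots+\beta_p=\beta\\\beta_j\ne0}}Z_{\beta_1}\cdots Z_{\beta_p}.$$

Consider a product of monomials which contributes to $q^n$ in this expression. Lemma \ref{lem:crude} gives $\sum(H\beta_j)^2\ge(1-2\varepsilon)d^2$. So one factor, say $I_{n_1,\beta_1}q^{n_1}$, has $H\beta_1\ge(1-2\varepsilon)d$. Applying the lemma to the other factors gives $-n_1\ge(H\beta_1)^2/4T$. We expand $I_{n_1,\beta_1}$ by Theorem \ref{thm:wall}, and call the resulting nonzero terms the \emph{contributions} to $q^n$. The \emph{remainder} of a contribution is
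$$\alpha=\beta'+\beta_2+\dots+\beta_p.$$
It is effective or zero, and we put $a=H\alpha$.

\begin{lem}\label{lem:dom}
For $\varepsilon$ sufficiently small, each contribution involves a single class $\gamma=(0,D,-\delta,m)$, and $D$ is lightest. Moreover $\delta=\beta+\frac12D^2-\alpha$, $a\le C\varepsilon d$, and
\begin{equation}\label{equ:dom}
-n\le\tfrac12Q_D(\delta)+\frac{a^2}{2T}+Ca+C.
\end{equation}
\end{lem}
\begin{proof}
Put $y_i=H\delta_i$ and $\tau_i=H^2D_i$. Then $y_i\ge\eta d/2$, $\tau_i\ge T$ and $|\sum y_i+a-d|\le C$. By \eqref{equ:classes} and Lemma \ref{lem:crude},
\begin{equation}\label{equ:pre}
-n\le\sum m_i+\frac{a^2}{2T}+Ca+C.
\end{equation}
Together with Lemma \ref{lem:bound} and \eqref{equ:range}, this gives
$$\frac{(\sum y_i+a)^2}{2T}-\sum\frac{y_i^2}{2\tau_i}-\frac{a^2}{2T}\le\frac{\varepsilon d^2}{T}.$$
The left side is the sum of the nonnegative numbers
$$\frac{y_iy_j}T\ \ (i<j),\qquad y_i^2\Big(\frac1{2T}-\frac1{2\tau_i}\Big),\qquad\frac{y_ia}T.$$
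The $\tau_i$ are integers. So for small $\varepsilon$ we get $r=1$, $\tau_1=T$ and $a\le C\varepsilon d$. Now \eqref{equ:dom} follows from \eqref{equ:pre} and Lemma \ref{lem:light} ii).
\end{proof}

\subsection{The proof of Theorem \ref{thm:tower}}
i) Let $\beta$ be a root and put $n=1-g(\beta)$. There are finitely many roots of bounded degree, so we may assume that $d$ is large. We may also assume \eqref{equ:range}, as otherwise the bound holds. Then there is a contribution to $q^n$. By \eqref{equ:dom} and Lemma \ref{lem:light} iii),
$$-n\le\frac{(H\delta+a)^2}{2T}-a\Big(\frac{H\delta}T-C\Big)+C\le\frac{\big(d+\frac12HD^2\big)^2}{2T}+C.$$

ii) Choose $\gamma_0=(0,D,-\delta_0,m_0)$ with $J(\gamma_0)\ne0$, and with $m_0$ maximal for the given $\delta_0$. By Lemma \ref{lem:light} ii) we can write $\delta_0=D\ell_0+\frac12D^2$ with $\ell_0$ rational. For $\ell\in\ell_0+N^1_\zz$ put
$$\gamma_\ell=\gamma_0e^{\ell_0-\ell}=(0,D,-\delta_\ell,m_\ell),\qquad n_\ell=\tfrac16D^3-m_\ell.$$
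Then $\delta_\ell=D\ell+\frac12D^2$. By Lemma \ref{lem:light} i), $J(\gamma_\ell)=J(\gamma_0)$ and $m_\ell$ is maximal for $\delta_\ell$. The number $m_\ell-\frac12Q_D(\delta_\ell)$ does not depend on $\ell$, so
$$1-n_\ell=\tfrac12D\ell(\ell+D)+\kappa$$
for a constant $\kappa$.

Fix norms on $N^1$ and $N_1$. Let $U$ consist of the classes $\ell=k(H+u)$ with $k>0$, $uHD=0$ and $|u|<\varepsilon$. Let $\ell\in U\cap(\ell_0+N^1_\zz)$ with $k$ large, and put $\beta=D\ell$. Then $d=kT$ and
$$-n_\ell\ge(1-C\varepsilon^2)d^2/2T-Cd.$$
So every $n\le n_\ell$ satisfies \eqref{equ:range}. Take a contribution to such a power $q^n$, with class $(0,D',-\delta,m)$ and remainder $\alpha$.

We claim that $D'=D$. Since $\alpha$ is effective or zero, $|\alpha|\le Ca\le C\varepsilon k$. Hence $|\delta/k-HD|\le C\varepsilon$. On the other hand, \eqref{equ:range} and \eqref{equ:dom} give
$$(H\delta)^2/T-Q_{D'}(\delta)\le C\varepsilon k^2.$$
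By Lemma \ref{lem:light} iii) this implies $|\delta/k-HD'|\le C\sqrt\varepsilon$. There are finitely many lightest classes, and multiplication by $H$ is injective on $N^1$ by the hard Lefschetz theorem. The claim follows for small $\varepsilon$.

We claim next that $\alpha=0$. We have $\alpha=\delta_\ell-\delta\in V_D$, and
$$Q_D(\delta)=Q_D(\delta_\ell)-(2\ell+D)\alpha+Q_D(\alpha).$$
For small $\varepsilon$ the class $\frac12H+u$ is ample, so $\ell\alpha\ge ka/2$. Also $Q_D(\alpha)\le a^2/T$. Hence \eqref{equ:dom} and $a\le C\varepsilon k$ give
$$-n\le-n_\ell-\frac{ka}2+\frac{a^2}T+Ca+C\le-n_\ell-\frac{ka}4+C.$$
If $\alpha\ne0$, then $a\ge1$, and this contradicts $n\le n_\ell$ for large $k$.

So the contribution has $p=1$ and $\beta'=0$, and $\delta=\delta_\ell$. As $Z_0\in1+q\zz[[q]]$, equation \eqref{equ:classes} gives $-n\le m-\frac16D^3\le-n_\ell$. Thus there is no contribution for $n<n_\ell$. For $n=n_\ell$ the only possible one has $m=m_\ell$ and $n'=0$. It does occur in \eqref{equ:wall}, since $\mu(\gamma_\ell)\le-k+C<-s$. Therefore
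\begin{equation}\label{equ:top}
P_{D\ell}=\pm\chi(\O(-D),\gamma_\ell)\,J(\gamma_0)\,q^{n_\ell}+\text{higher powers of }q.
\end{equation}
By Riemann-Roch, $\chi(\O(-D),\gamma_\ell)\ge m_\ell-Ck>0$. So $D\ell$ is a root and $g(D\ell)=1-n_\ell$. Only finitely many $\ell$ in $U\cap(\ell_0+N^1_\zz)$ have bounded $k$, and the proof is complete.\qed

\section{Towers and the movable cone}\label{sec:cone}
\subsection{Flops}
The models of $X$ are smooth and are connected by flops \cite{Kollar}. We identify their spaces $N^1$ by strict transform, and their spaces $N_1$ dually. The cone $\Mov(X)$ is the closure of the union of their ample cones. Each big class in $\Mov(X)$ is nef and semiample on some model \cite{Kawamata,BCHM}.

Suppose that a birational contraction $f$ of a model has fibers of dimension at most one. Then $R^1f_*\O=0$, so $H^1(\O_\Gamma)=0$ and $\chi(\O_\Gamma)\ge1$ for every contracted one dimensional subscheme $\Gamma$. By \eqref{equ:GV},
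\begin{equation}\label{equ:genus0}
g(\beta)=0\quad\text{for every root $\beta$ with }f_*\beta=0.
\end{equation}

For a flop, let $Z_{\rm exc}$ be the part of $Z$ in the contracted classes. The series $Z/Z_{\rm exc}$ is the same on the two sides of the flop \cite{Toda-flop,Calabrese}. By \eqref{equ:GV} and \eqref{equ:genus0}, the invariants $n_{g,\beta}$ with $g>0$ do not depend on the model. Hence neither do the towers. Since roots are effective, a tower is positive on the ample cone of every model. This proves
$$\Mov(X)\subset\C^\vee.$$

\subsection{The proof of Theorem \ref{thm:cone}}
Assume that $X$ is general.

\begin{prop}\label{prop:boundary}
A class $L$ of type a), b), c) or d) does not lie in the interior of $\C^\vee$.
\end{prop}
\begin{proof}
In the first three cases we work on the model in question. Let $A$ be an integral ample class. If $L$ is in the interior of $\C^\vee$, there is a $c>0$ with
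\begin{equation}\label{equ:int}
Lx\ge c\,Ax\qquad\text{for all }x\in\C.
\end{equation}

In case d), take a root on a tower; one exists by Corollary \ref{cor:HD}. Its images under the powers of the automorphism are nonzero integral points of $\C$. On them $L$ takes arbitrarily small values, which contradicts \eqref{equ:int}.

In the other cases, for each $\varepsilon>0$ choose a rational class $H$ such that $H-L$ and $L+\varepsilon A-H$ are ample. Let $D$ be a lightest class for an integral multiple of $H$, and put $x=HD$. Then $x\in\C$ by Corollary \ref{cor:HD}, and $Ax>0$.

In case a), since $D$ is effective and $L$ is nef,
$$Lx=LHD\le L(L+\varepsilon A)D=\varepsilon\,LAD\le\varepsilon\,Ax.$$
This contradicts \eqref{equ:int} for $\varepsilon<c$.

In cases b) and c), Lemma \ref{lem:active} gives a class $S$ with $L^2S=0$ which is active for every polarization. Here we use that every smooth rational surface contains one of the curves listed in that lemma. So $H^2D\le H^2S$, and the right side tends to $0$ with $\varepsilon$. Applying Lemma \ref{lem:light} iii) to $AD$ gives
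$$(Ax)^2\ge(A^2D)(H^2D)\ge H^2D.$$
Hence
$$Lx\le Hx=H^2D\le\sqrt{H^2D}\;Ax\le\sqrt{H^2S}\;Ax.$$
This again contradicts \eqref{equ:int} for small $\varepsilon$.
\end{proof}

Let $L$ be a big class in the boundary of $\Mov(X)$. On some model it defines a birational contraction $f$. If $f$ were small, the classes near $L$ would have no divisor in their stable base loci, and $L$ would be an interior point. So $f$ contracts a prime divisor $E$. Run the minimal model program over the target of $f$ with boundary a small multiple of $E$. By the negativity lemma it cannot end while $E$ survives. So after a sequence of flops $E$ becomes exceptional. The class $L$ is still nef, and $L^2E=0$. Thus $L$ is of type b).

Now suppose that $M\in\C^\vee$ is not in $\Mov(X)$, and let $A$ be ample. The open segment from $A$ to $M$ lies in the interior of $\C^\vee$, and it meets the boundary of $\Mov(X)$ at a class $L$. If $M$ is big, then so is $L$, and this contradicts Proposition \ref{prop:boundary}. For arbitrary $M$, we have shown that the interior of $\C^\vee$ meets the boundary of $\Mov(X)$ in a nonempty open set. By Proposition \ref{prop:boundary} this is impossible under the density hypothesis. Hence $\C^\vee=\Mov(X)$ in that case, and we conclude by duality.\qed

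\subsection{The proofs of the corollaries}
\begin{proof}[Proof of Corollary \ref{cor:mds}]
The rational classes are dense in the boundary of $\Mov(X)$, and each such class $L$ is semiample on a model. If the associated contraction is birational, then $L$ is of type b). If its target has dimension at most one, then $L$ is of type a). Otherwise the contraction is a genus one fibration. Then either $L$ is of type c), or there is a degenerate divisor $E$.

A degenerate divisor is negative on some curve in a fiber. If it maps to a curve, this is Zariski's lemma, and if it maps to a point, it follows from the negativity lemma on a general hyperplane section. Flops over the base keep $E$ degenerate. So the minimal model program over the base makes $E$ exceptional, and $L$ is of type b). Theorem \ref{thm:cone} now gives $\C=\Mov(X)^\vee$.

This cone contains the dual of the effective cone. An interior point of the closure of a convex cone lies in the cone itself, which gives the last assertion.
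\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:finite}]
The second assertion is \eqref{equ:genus0}. Suppose that $f$ contracts a prime divisor $E$ to a point. After flops over $\overline X$ we may assume that $E$ is exceptional, and hence active. Let $L$ be the pullback of an ample divisor on $\overline X$, let $A$ be an ample divisor, and put $H=L+\varepsilon A$ with $\varepsilon>0$ rational. A lightest class $D$ satisfies
$$2\varepsilon\,LAD\le H^2D\le H^2E=\varepsilon^2A^2E.$$
Since $LAD$ is a nonnegative integer, it vanishes for small $\varepsilon$. The curve class $LD$ is pseudoeffective, so $LD=0$. The roots $D\ell$ of Theorem \ref{thm:tower} are therefore effective classes of degree zero on $L$. They lie in the kernel of $f_*$.
\end{proof}

\section{An example}\label{sec:ex}
Let $\pi:X\to\pp^2$ be a general Calabi-Yau Weierstrass fibration. Let $E$ be its section and $S$ the preimage of a line. These two classes generate the monoid of effective divisor classes. The cone of curves is spanned by the class $e=SE$ of a line in $E$ and the class $f=S^2$ of a fiber. We have
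$$S^3=0,\qquad S^2E=1,\qquad SE^2=-3,\qquad E^3=9.$$
The nef and movable cones coincide and consist of the classes $H=xS+y(E+3S)$ with $x,y\ge0$. The two boundary rays are of types c) and b). So $\C$ is the whole cone of curves.

We can also list towers explicitly. Both $E$ and $S$ are active by Lemma \ref{lem:active}, and
$$H^2E=x^2,\qquad H^2S=2xy+3y^2.$$
So $E$ is lightest for $x\le3y$, and $S$ is lightest for $x\ge3y$. For $D=E$ or $S$, the argument of Lemma \ref{lem:active} also shows that no pure sheaf has the same $\ch_1$ and $\ch_2$ as $\O_D$ and a larger $\ch_3$. We may therefore take $\gamma_0=\ch(\O_D)$, $\ell_0=0$ and $\kappa=1$.

For $D=E$ we obtain the tower spanned by $e$. For large $a$, formula \eqref{equ:top} gives the familiar values of the local projective plane:
$$g(ae)=\tfrac12(a-1)(a-2),\qquad n_{g(ae),ae}=\pm\tfrac12(a+1)(a+2).$$

For $D=S$ we have $SH=ye+(x+3y)f$. Hence every rational ray in the region
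$$\{ae+bf\mid b\ge6a>0\}$$
is a tower. Every sufficiently large integral class $\beta=ae+bf$ on such a ray is a root, with
$$g(\beta)=1+ab-\tfrac12(3a^2-a),\qquad n_{g(\beta),\beta}=\pm3\Big(3+ab-\tfrac12(3a^2+a)\Big).$$
Conjecture \ref{con} A) concerns the rays with $b>3a>0$. It therefore holds for $b\ge6a$, while the range $3a<b<6a$ is not covered by our results.

\end{document}
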